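\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\Kb}{\overline{\mathcal K}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Vassiliev invariants of complex polynomial knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{finite-type invariants, embedding calculus, polynomial knots, polynomial automorphisms}

\begin{abstract}
We use evaluation maps to build a finite-type theory for closed embeddings of the affine line in affine three-space over an algebraically closed field of characteristic zero. In this setting a crossing carries a non-zero scalar in place of a sign. We prove the analogue of Kontsevich's integration theorem: every primitive weight system of order at least three, with any number of loops, comes from a finite-type invariant. The invariant is preserved by tame automorphisms, and by all polynomial automorphisms if the number of loops is odd. These invariants are independent, and their number grows faster than any polynomial. An invariant with many loops bounds the degree of every coordinate from below, so the algebraic bridge number of lines in $\C^3$ is unbounded.
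\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kontsevich showed that every weight system on chord diagrams comes from one of Vassiliev's knot invariants \cite{Va90,Ko93,BN95}. Budney, Conant, Scannell and Sinha \cite{BCSS} proposed to obtain these invariants from the evaluation maps which a knot induces on configuration spaces; for later progress see \cite{BCKS,Kos,BH}. Among their applications is a lower bound, in terms of the first Vassiliev invariant, for the degree of a real polynomial knot. Here we apply evaluation maps to polynomial knots with \emph{complex} coefficients. No classical knot is present, and yet there is a finite-type theory in all orders.

Let $k$ be an algebraically closed field containing $\Qb\subset\C$. A \emph{knot over $k$} is a closed embedding $f=(x,y,z)\colon\A^1\to\A^3$, that is, a triple of generators of the algebra $k[t]$. The role of ambient isotopy is played by polynomial automorphisms of $\A^3$. We write $G$ for the group generated by those automorphisms which fix one of the three coordinate functions. It contains all tame automorphisms.

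A \emph{diagram} is an immersion $(x,y)\colon\A^1\to\A^2$ whose only singularities are ordinary double points, with preimages $(a_1,b_1),\dots,(a_m,b_m)$. In this case $k[x,y]$ consists of the polynomials with equal values at $a_i$ and $b_i$ for all $i$. So $(x,y,z)$ is a knot exactly when the \emph{heights} $h_i=z(a_i)-z(b_i)$ are non-zero, and the heights determine this knot up to $G$. A crossing change replaces one height by another element of $k^*$.

Our invariants take values in the graded ring
$$H^*(k)=\varinjlim_A H^*(S_A;\Q),$$
where $A$ runs over the smooth finitely generated $\Qb$-subalgebras of $k$, and $S_A$ is the manifold of complex points of $\operatorname{Spec}A$. An element $u\in k^*$ is a map $S_A\to\C^*$ for large $A$, and so has a class $\ell(u)\in H^1(k)$. The class $\ell(h_i)$ replaces the sign of a crossing.

A classical weight system is a locally constant function of the endpoints of $n$ chords on $\R$. Ours is a cohomology class on the configuration space of the endpoints of $n$ chords on $\C$, subject to a four-term relation (Definition~\ref{D:weight}). Primitive weight systems are graded by an order $n$ and a number of loops $g$. They are counted by connected unitrivalent graphs, with the sign rule appropriate to even dimensions (Proposition~\ref{P:graphs}).

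\begin{theorem}\label{T:main}
Let $w$ be a primitive weight system of order $n\geq3$ with $g$ loops, and let $N=2n+g-1$. There is a function $\nu_w$ from knots over $k$ to $H^N(k)$, natural in $k$ and zero on straight lines, with the following properties.
\begin{enumerate}
\item $\nu_w(\Phi\circ f)=\nu_w(f)$ for all $\Phi\in G$. If $g$ is odd, this holds for every polynomial automorphism $\Phi$.
\item $\nu_w$ has type $n$ and symbol $w$. That is, for each diagram there are classes $c_I\in H^*(k)$, independent of the heights, such that
$$\nu_w(x,y,z)=\sum_{I=\{i_1<\dots<i_j\},\ j\leq n}\ell(h_{i_1})\cdots\ell(h_{i_j})\,c_I,$$
and $c_I=w(a_{i_1},b_{i_1};\dots;a_{i_n},b_{i_n})$ when $j=n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:second}
\begin{enumerate}
\item For every $n$ there is a knot over $\C$ at which the invariants $\nu_w$ take linearly independent values, as $w$ runs over a homogeneous basis of the primitive weight systems of orders $3,\dots,n$.
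\item For large $N$, there are at least $2^{\sqrt N/2-2}$ independent primitive weight systems whose invariants lie in $H^N$.
\item If $w$ has $g$ loops and $\nu_w(x,y,z)\neq0$, then each of $x,y,z$ has degree at least $g-1$.
\end{enumerate}
\end{theorem}

A \emph{coordinate} of $\C^3$ is a component of a polynomial automorphism. The least degree of a coordinate on a knot is an algebraic counterpart of bridge number.

\begin{corollary}\label{C:bridge}
For every $d$ there is a closed embedding $\C\to\C^3$ on which every coordinate of $\C^3$ has degree greater than $d$.
\end{corollary}

The construction rests on the fact that a knot with transcendental coefficients is the generic member of a family of smooth embeddings $\R^2\to\R^6$. Each member is unknotted, but the family need not be. In Section~\ref{S:tower} we integrate weight systems to cohomology classes of the space of such embeddings. The deep input is the computation by Arone and Turchin \cite{AT14,AT15} of the Taylor tower of this space. The use of cycles which resolve double points goes back to Vassiliev and to Cattaneo, Cotta-Ramusino and Longoni \cite{CCL}. In Section~\ref{S:def} we evaluate these classes on polynomial knots.

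The main difficulty is that a polynomial automorphism is very far from having compact support, so knotting could escape to infinity. In Section~\ref{S:inv} we rule this out, by doubling when $g$ is odd and by a degree count in spaces of braids when $g$ is even. Section~\ref{S:ex} gives examples of weight systems, and Section~\ref{S:geo} completes the proof of Theorem~\ref{T:second}.

Complex polynomial knots have been studied mainly through Abhyankar's question \cite{Ab78} whether each can be rectified, that is, carried to a straight line by an automorphism. Lines in the plane can be \cite{AM75,Su74}, and lines in $\C^3$ can be rectified holomorphically \cite{Ka92}. Over $\R$, Shastri \cite{Sh92} obstructed rectification by classical knot theory. Wendt and Wittich \cite{WW26} recently introduced motivic coverings of the complement in search of invariants. Frolov and Dorofeev \cite{FD26} showed that the first Alexander sheaf vanishes for every complex line. The knots of Theorem~\ref{T:second}(1) are of course not rectifiable. A single one-loop invariant suffices for that conclusion, whereas our subject is the whole hierarchy.

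We do not prove that the $\nu_w$ classify knots over $k$. Nor do we know whether those with even $g$ are preserved by automorphisms outside $G$. The completeness of finite-type invariants of classical knots is untouched by our results.

All homology and cohomology is rational.

\section{Long planes and their evaluation maps}\label{S:tower}

Let $\K$ be the space of smooth embeddings $\R^2\to\R^6$ which are standard outside a compact set. When convenient we use the equivalent space of embeddings $D^2\to D^6$ which are standard near the boundary. Let $\Kb$ be the homotopy fiber of the inclusion of $\K$ in the corresponding space of immersions. By the Smale--Hirsch theorem, that space of immersions is $\Omega^2V_{6,2}$, where $V_{6,2}$ is the Stiefel manifold. Both $\K$ and $\Kb$ are connected, and connected sum $\#$ makes them homotopy associative and homotopy commutative $H$-spaces. By the Milnor--Moore theorem, their primitive cohomology classes are the linear functions on their rational homotopy groups.

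\subsection{Weight systems}

Write $C_p(M)$ for the space of $p$ distinct ordered points in $M$, and $C_p=C_p(\C)$. We identify $\C$ with $\R^2$. A point of $C_{2n}$ is regarded as a list of chords $(a_1,b_1;\dots;a_n,b_n)$. The residue $H^*(C_p)\to H^{*-1}(C_{p-1})$ along a diagonal is integration over a small circle around that diagonal.

\begin{definition}\label{D:weight}
A \emph{weight system} of order $n$ and degree $N$ is a class $w\in H^{N-n}(C_{2n})$ such that
\begin{itemize}
\item $w$ is invariant under $a_i\leftrightarrow b_i$ and alternating under permutations of the chords;
\item the class $R(a,b,c)=\Res_{a'=a}\,w(a,b;a',c;a_3,b_3;\dots;a_n,b_n)$ is invariant under cyclic permutations of $a,b,c$.
\end{itemize}
It is \emph{primitive} if, for $0<j<n$, it vanishes on the subspace where the first $j$ chords lie in the left half-plane and the others in the right half-plane. In that case we say that $w$ has $g=N-2n+1$ \emph{loops}.
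\end{definition}

\begin{definition}\label{D:sing}
Let $B$ be a compact manifold, possibly with boundary. A \emph{family with $n$ double points} over $B$ consists of a map $c=(a_1,b_1;\dots;a_n,b_n)\colon B\to C_{2n}$ and a smooth family of long immersions $e_{\beta,h}\colon\R^2\to\R^6$, for $(\beta,h)\in B\times(D^2)^n$, such that
\begin{itemize}
\item the double points of $e_{\beta,h}$ are exactly the pairs $\{a_i(\beta),b_i(\beta)\}$ for which $h_i=0$;
\item the map $(t,t',h_i)\mapsto e_{\beta,h}(t)-e_{\beta,h}(t')$ has positive Jacobian at $(a_i,b_i,0)$;
\item the family is null-homotopic in the space of long immersions.
\end{itemize}
Restricting to $|h_i|=1$ gives a map $B\times T^n\to\K$. A class $v\in H^N(\K)$ \emph{integrates} $w$ if, for every such family, the integral of $v$ over $T^n$ is $c^*w\in H^{N-n}(B)$.
\end{definition}

If $v$ integrates a weight system of order $n$, then its integral over $T^j$ is zero for every family with $j>n$ double points. Indeed, such a family gives one with $n$ double points over $B\times T^{j-n}$, whose map $c$ does not depend on the second factor.

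\subsection{The Taylor tower}

For an open set $U\subset\R^2$ with compact complement, let $F(U)$ be the chain complex of the space of long embeddings $U\to\R^6$ modulo immersions. Thus $F(\R^2)$ is the chain complex of $\Kb$. Let $F\to T_p$ be the $p$th Taylor approximation of $F$, and let $L_p$ be the fiber of $T_p\to T_{p-1}$.

The ring $H^*(C_p(\R^6))$ is generated by the Gauss classes $\omega_{ij}=\omega_{ji}$ of degree five. They are subject to $\omega_{ij}^2=0$ and the Arnold relation $\omega_{ij}\omega_{jl}+\omega_{jl}\omega_{li}+\omega_{li}\omega_{ij}=0$. The normalized part $\widehat H^*(C_p(\R^6))$ is spanned by the monomials which involve all $p$ indices. It is the cohomology of the normalized chain complex $\widehat C(p)$, the total fiber of the maps which forget points.

\begin{theorem}[Weiss \cite{We99,We04}; Arone and Turchin \cite{AT14,AT15}]\label{T:AT}
\mbox{}
\begin{enumerate}
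\item The functor $T_p$ is polynomial of degree at most $p$. The layer $L_p(U)$ is the complex of $\Sigma_p$-invariant cochains on $C_p(U)$, with coefficients in $\widehat C(p)$, which vanish near the diagonals and near the infinity of $\R^2$. This identification is made by the $p$th evaluation map.
\item By Poincar\'e duality, $H^*(L_p(\R^2))$ is a regrading of $\big(\widehat H^*(C_p(\R^6))\otimes H^*(C_p)\big)^{\Sigma_p}$. Up to a non-zero factor, the first differential in the cohomology spectral sequence of the tower is the symmetrization of $\omega\otimes\alpha\mapsto\omega|_{i=j}\otimes\Res_{t_i=t_j}\alpha$, where $\omega_{ii}=0$.
\item All higher differentials vanish.
\end{enumerate}
\end{theorem}

Parts (2) and (3) are the description of the tower by the Koszul complex of \cite{AT14}, whose dual is written out in \cite{AT15}. They rest on the relative formality of the little discs operads, and apply to $\R^m\subset\R^d$ for $d\geq 2m+2$.

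\subsection{Integration}

Let $\rho$ be the involution of $\K$ which conjugates by reflection in the first coordinate of both $\R^2$ and $\R^6$.

\begin{proposition}\label{P:integrate}
Every primitive weight system $w$ of degree $N\geq5$ is integrated by a primitive class $v\in H^N(\K)$ with $\rho^*v=(-1)^Nv$.
\end{proposition}

\begin{proof}
Let $n$ be the order of $w$. Put
$$W=\sum\omega_{a_1b_1}\cdots\omega_{a_nb_n}\otimes w(a_1,b_1;\dots;a_n,b_n)\in H^N(L_{2n}(\R^2)),$$
where the sum runs over perfect matchings of $2n$ points. In the first differential of $W$, collect the terms with a given triple $\{a,b,c\}$ and given remaining chords. Up to a common factor they are
$$\omega_{ab}\omega_{ac}\otimes R(a,b,c)+\omega_{bc}\omega_{ba}\otimes R(b,c,a)+\omega_{ca}\omega_{cb}\otimes R(c,a,b).$$
This vanishes by Definition~\ref{D:weight} and the Arnold relation. By Theorem~\ref{T:AT}(3), $W$ extends to a class on $T_{2n}(\R^2)$. Let $\bar v\in H^N(\Kb)$ be the pullback of such an extension.

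A family with $n$ double points lifts to $\Kb$ by means of any null-homotopy through immersions. We compute $\bar v$ on such a lift. Given $c\in C_{2n}$, choose small disjoint discs $D_1,\dots,D_{2n}$ around its points. For a functor $E$, let $\cre_cE$ be the total fiber of the cube
$$I\mapsto E\Big(\R^2\setminus\bigcup_{i\in I}D_i\Big).$$
These complexes form a local system on $C_{2n}$. Their maps to $E(\R^2)$ give a homomorphism $H_*(C_{2n};\cre E)\to H_*(E(\R^2))$, natural in $E$. Since $\cre T_{2n-1}$ is acyclic, we have $\cre T_{2n}\simeq\cre L_{2n}$. The complex $\cre_cL_{2n}$ consists of the cochains supported on $D_1\times\dots\times D_{2n}$, so it is $\widehat C(2n)$ shifted down by $4n$. For $E=L_{2n}$, the homomorphism above is Poincar\'e duality followed by symmetrization.

For $I\subset\{1,\dots,2n\}$, let $P_I$ be the product over the $n$ chords of $D^2$ if $I$ contains an end of the chord, and of $S^1$ otherwise. For $h\in P_I$, the immersion $e_{\beta,h}$ is an embedding away from the discs indexed by $I$. So the family gives a map of cubes from the chains on $P_I$ to the cube which defines $\cre_{c(\beta)}F$, continuously in $\beta$. The total fiber of the first cube is the $n$th tensor power of the reduced chains of a circle, and is generated by $[T^n]$. Hence, for $\zeta\in H_*(B)$, the class $\zeta\times[T^n]$ lifts to $H_*(C_{2n};\cre F)$. Its image in $H_*(T_{2n}(\R^2))$ therefore lifts to $H_*(L_{2n}(\R^2))$.

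The lowest homology of $\widehat C(2n)$ lies in degree $5n$, and $W$ sees only the projection to this group. The projection of our lift is $c_*\zeta\otimes\theta$, where $\theta$ is the image of the fundamental class under the evaluation map
$$\prod_{i=1}^n\partial(D_{a_i}\times D_{b_i}\times D^2)\longrightarrow C_{2n}(\R^6),\qquad(t_i,t_i',h_i)_i\mapsto\big(e_{\beta,h}(t_i),e_{\beta,h}(t_i')\big)_i.$$
The source is a product of five-spheres. By the condition on the Jacobian, $\omega_{a_ib_i}$ pulls back to the generator of the $i$th sphere. Every other Gauss map extends over the product of the six-balls. Thus $\theta$ is dual to the given matching, and
$$\langle\bar v,\zeta\times[T^n]\rangle=\langle w,c_*\zeta\rangle$$
up to a non-zero factor depending only on $n$ and $N$. After rescaling, $\bar v$ integrates $w$ on all lifted families.

Next let $[m]$ be the map sending a knot to the sum of $m$ copies of itself. The diagonal $T^n\subset T^{mn}$ is homologous to a sum of $m^n$ coordinate tori, one for each way of assigning the double points to the copies. Each of these tori belongs to a family with $n$ double points. As $w$ is primitive, only the $m$ constant assignments contribute. So $[m]^*\bar v$ integrates $mw$. On products of $r$ primitive classes, $[m]^*$ acts by $m^r$. The primitive component of $\bar v$ is therefore a combination $\sum\lambda_m[m]^*\bar v$ with $\sum\lambda_mm=1$, and it also integrates $w$.

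The rational homotopy of $V_{6,2}$ lies in degrees $4$, $5$ and $7$. So $\pi_N(\Kb)\to\pi_N(\K)$ is rationally injective for $N\geq5$, and our primitive class is pulled back from a primitive class $v$ on $\K$.

Finally, $\rho$ changes the sign of each of the $n$ Jacobians, and it reflects the chords. A reflection of $\C$ acts on $H^{N-n}(C_{2n})$ by $(-1)^{N-n}$, because this ring is generated by the classes $\ell(t_i-t_j)$. Thus $\rho^*v$ is primitive and integrates $(-1)^Nw$. We replace $v$ by $\frac12\big(v+(-1)^N\rho^*v\big)$.
\end{proof}

From now on $w$ is a non-zero primitive weight system of order $n\geq3$, and $v$ is as in the proposition. Proposition~\ref{P:graphs} below, whose proof is independent of Sections~\ref{S:def} and~\ref{S:inv}, shows that $g\geq1$. Hence $N\geq2n\geq6$.

\section{Polynomial knots as families of smooth knots}\label{S:def}

Whenever finitely many algebraic objects over $k$ are under discussion, we choose $A\subset k$ so large that they are defined over $A$ and keep their stated properties at each point of $S=S_A$. We let $B\subset S$ be a compact submanifold with boundary onto which $S$ deformation retracts.

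Two facts about $H^*(k)$ will be used. First, $H^j(k)=0$ if $j$ exceeds the transcendence degree of $k$, because $S$ is affine. Second, $H^*(k)\to H^*(k')$ is injective for an extension $k\subset k'$. Indeed, by the Nullstellensatz, the inclusion $A\to k$ extends to a homomorphism $A'\to k$ for any finitely generated $A'$ with $A\subset A'\subset k'$.

\subsection{Definition of $\nu_w$ on normal knots}

\begin{definition}
A triple $(x,y,z)$ is \emph{normal} if its entries are monic, of positive degrees $d_1,d_2,d_3$ with greatest common divisor one.
\end{definition}

For such degrees the map $\mu(t)=(t^{d_1},t^{d_2},t^{d_3})$ is injective, and it is an immersion away from $0$. Let $\K(\mu)$ be the space of smooth embeddings $\C\to\C^3$ which agree with $\mu$ outside a compact set. The map $\mu$ is a weighted cone on a circle in $S^5$, and that circle is unknotted. So an orientation-preserving diffeomorphism of $\C^3$ identifies $\K(\mu)$ with $\K$. A homotopy inverse of this identification is $K\mapsto K_0\#K$, where $K_0\in\K(\mu)$ is arbitrary and $K$ is inserted in a small ball. In particular the identification is canonical up to homotopy.

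For a normal triple $f$ and $R>0$, put
$$f^R(t)=\big(R^{-d_1}x(Rt),\,R^{-d_2}y(Rt),\,R^{-d_3}z(Rt)\big),\qquad e^R=\chi f^R+(1-\chi)\mu,$$
where $\chi$ is a cutoff function equal to $1$ for $|t|\leq1$ and to $0$ for $|t|\geq2$. These are families of maps parametrized by $B$. As $R\to\infty$, the family $e^R$ tends uniformly to $\mu$, together with its derivatives. So for large $R$ all double points and singular points of $e^R$ lie in $|t|<1$, and they are those of $f^R$. If $f$ is a knot, we obtain a map $e^R\colon B\to\K(\mu)\cong\K$, whose homotopy class does not depend on $R$.

\begin{definition}
For a normal knot $f$, let $\nu_w(f)\in H^N(k)$ be the class of $(e^R)^*v\in H^N(B)=H^N(S)$.
\end{definition}

This is compatible with enlarging $A$, and it is natural in $k$. It vanishes on normal knots of degrees $(1,1,1)$, since these form an affine space.

\subsection{$\nu_w$ has type $n$}

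\begin{lemma}\label{L:null}
If $f$ is a normal triple and $(x,y)$ is an immersion, then for large $R$ the family $e^R$ is null-homotopic in the space of immersions.
\end{lemma}

\begin{proof}
On the disc $|t|\leq2$ the derivative of $e^R$ is linearly homotopic, through injective maps and relative to the boundary, to its complex linear part $\partial_te^R$. This vector never lies on the $z$-axis. So it lies in the complement of the ray $\{(0,0,r):r\geq0\}$, which is a contractible subset of $\C^3\setminus0$. Now apply the Smale--Hirsch theorem.
\end{proof}

\begin{proposition}\label{P:type}
Let $(x,y)$ be a diagram with $m$ double points, where $x$ and $y$ are monic and non-constant. Let $z_h$ be a monic polynomial of fixed large prime degree with heights $h=(h_1,\dots,h_m)$, chosen to depend affinely on $h$. Then the formula of Theorem~\ref{T:main}(2) holds for the knots $(x,y,z_h)$.
\end{proposition}

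\begin{proof}
We have a family of normal knots over $S\times(\C^*)^m$. By the K\"unneth theorem, the resulting class is $\sum_I\ell(h_{i_1})\cdots\ell(h_{i_j})c_I$ with $c_I\in H^*(S)$. Here $c_I$ is the integral over the torus on which $|h_i|=1$ for $i\in I$ and $h_i=1$ otherwise.

Letting these $h_i$ range over the unit disc gives a family with $|I|$ double points. The Jacobians are non-zero because the double points of the diagram are ordinary, and positive because the maps are holomorphic. The null-homotopy comes from Lemma~\ref{L:null}. Thus $c_I=0$ for $|I|>n$, and $c_I$ is the pullback of $w$ for $|I|=n$. For given heights in $k^*$, pull back along the corresponding section of $S\times(\C^*)^m\to S$.
\end{proof}

\section{Invariance under automorphisms}\label{S:inv}

Both of our invariance arguments meet a family of linear maps of the normal space. The next lemma disposes of it.

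\begin{lemma}\label{L:GL}
Let $M\in GL_2(k(t))$. For $A$ large and all sufficiently large real $t$, the map $B\to GL_2(\C)\subset GL_4(\R)$ given by $M(t)$ is defined and null-homotopic.
\end{lemma}

\begin{proof}
Write $M$ as a product of elementary matrices and a diagonal matrix. Enlarge $A$ so that the leading coefficients of the numerators and denominators of all their non-zero entries are squares of units. For large $t$, the map is then homotopic to $\operatorname{diag}(u_1^2,u_2^2)$ with $u_i\colon B\to\C^*$. This is null-homotopic, since $\pi_1(SO_4)$ has order two.
\end{proof}

\subsection{An odd number of loops}

Here we use the disc model of $\K$, with a base point $*\in\partial D^2$. A family $e\colon B\to\K$ has a normal framing, unique up to homotopy, which is standard at $*$.

\begin{lemma}\label{L:double}
Let $e,e'\colon B\to\K$. Suppose there is a family $\psi$ of orientation-preserving diffeomorphisms of $D^6$, not necessarily fixed on the boundary, such that $\psi\circ e=e'$ and $\psi$ matches the normal framings up to homotopy. Then $\rho e\#e$ and $\rho e'\#e'$ are homotopic.
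\end{lemma}

\begin{proof}
The family $\psi$ fixes $D^2$ pointwise near $\partial D^2$, and its normal derivative at $*$ is null-homotopic. By uniqueness of collars and tubular neighborhoods, we may deform $\psi$ to be the identity near $*$ and a product near $\partial D^6$, while it continues to fix $D^2$ near $\partial D^2$. This changes $\psi\circ e$ by a homotopy in $\K$.

Identify $(D^6\setminus *,\,D^2\setminus *)$ with a pair of half-spaces, and extend everything by reflection. We get a family of compactly supported diffeomorphisms of $\R^6$ which carries $\rho e\#e$ to $\rho e'\#e'$. Conjugating by a long translation normal to $\R^2$ deforms this family to one supported away from all the knots $\rho e\#e$.
\end{proof}

\begin{proposition}\label{P:even}
Suppose that $N$ is even. If $f$ and $f'=\Phi\circ f$ are normal knots, where $\Phi$ is any automorphism of $\A^3$, then $\nu_w(f)=\nu_w(f')$.
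\end{proposition}

\begin{proof}
Let $P(X,Y,Z)=(X^{d_2d_3},Y^{d_1d_3},Z^{d_1d_2})$, where the $d_i$ are the degrees of $f$, and let $\varrho=|P|^2$. The sets $\{\varrho\leq r\}$ are smooth convex balls, and they are permuted by the rescaling which defines $f^R$. Take the ball whose boundary meets $\mu$ at $|t|=3$. For large $R$, the parts of $f^R$ and $e^R$ in this ball are isotopic as families of neat discs, by linear interpolation. So for large $r$, the family of pairs cut out by $f$ in $\{\varrho\leq r\}$ is isomorphic to the family $(D^6,e(D^2))$, where $e\colon B\to\K$ defines $\nu_w(f)$.

Let $P'$ be the composite of $\Phi$ with the analogous map for $f'$, and let $\varrho'=|P'|^2$. Then $f$ cuts out in $\{\varrho'\leq r'\}$ the family of pairs belonging to $e'$, which defines $\nu_w(f')$.

We compare these two families, in the spirit of Durfee's uniqueness of algebraic neighborhoods \cite{Du83}. By resolution of singularities, $\A^3$ has a smooth projective compactification with the following properties. The boundary $D$ has simple normal crossings. The maps $P$ and $P'$ extend to morphisms to $\mathbb P^3$. The closure of the knot meets $D$ transversally at a smooth point. For large $A$, all this holds fiberwise over $S$, and all strata of $D$ are smooth over $S$.

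Near a point of $D$, choose fiber coordinates centered at that point in which $D=\{u_1\cdots u_j=0\}$. At the end of the knot, arrange that the knot is the $u_1$-axis. Elsewhere take the chart to be disjoint from the knot. Since $P$ is a finite map of $\A^3$, it sends all of $D$ to infinity. Hence
$$\varrho=|u_1|^{-2m_1}\cdots|u_j|^{-2m_j}\,\vartheta,$$
where all $m_i$ are positive and $\vartheta$ is smooth and positive. The same is true of $\varrho'$.

Let $\xi$ be the vector field which generates the radial contraction of $(u_1,\dots,u_j)$. It vanishes at the center of the chart, so $\xi\log\varrho$ and $\xi\log\varrho'$ are positive nearby. The part of $D$ over $B$ is compact. A partition of unity therefore gives a fiberwise vector field, defined outside a compact subset of $B\times\C^3$ and tangent to the knots, along which both $\varrho$ and $\varrho'$ have positive derivative.

For large $r$ and $r'$, it follows that the sets
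$$\big\{(\varrho/r)^{1-\tau}(\varrho'/r')^{\tau}\leq1\big\},\qquad0\leq\tau\leq1,$$
form a smooth family of compact domains with boundaries transverse to the knots. By Ehresmann's theorem, the two families of pairs are isomorphic, by a map which is the identity near $f(0)$. We obtain a family $\psi$ of diffeomorphisms of $D^6$ which carries $e(D^2)$ to $e'(D^2)$. Near $e(0)$ it is $\Phi$, up to the rescalings and the fixed identifications with $D^6$.

The induced diffeomorphisms of $D^2$ are positive dilations near $0$. By Smale's theorem $\operatorname{Diff}^+(D^2)\simeq SO_2$, they form a null-homotopic family. By isotopy extension we may thus assume that $\psi\circ e=e'$.

The normal framing of $e$ corresponds to that framing of the whole curve $f$ which is $(\partial_Y,\partial_Z)$ at large real $t$, and likewise for $e'$. Whether $\psi$ matches the framings can be tested at $t=0$, where $\psi$ is $\Phi$. Whether $\Phi$ matches them can in turn be tested at large real $t$. There the normal derivative of $\Phi$, in the basis $(\partial_Y,\partial_Z)$, is given by a matrix in $GL_2(k(t))$, and Lemma~\ref{L:GL} applies.

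Lemma~\ref{L:double} now gives $\rho e\#e\simeq\rho e'\#e'$. Since $v$ is primitive and $\rho^*v=v$, we conclude that $2e^*v=2e'^*v$.
\end{proof}

\subsection{An even number of loops}

When $N$ is odd, doubling kills $v$. We show instead that what happens at infinity is a family of braids, and that $v$ vanishes on such families.

\begin{proposition}\label{P:odd}
Suppose that $N$ is odd. If $f$ and $f'=\Phi\circ f$ are normal knots, where $\Phi$ fixes a coordinate function, then $\nu_w(f)=\nu_w(f')$.
\end{proposition}

\begin{proof}
We may suppose that $\Phi$ fixes $X$. Let $d=\deg x$. Let $\mathcal Y$ be the space of \emph{closed braids}, that is, of smooth maps $\gamma\colon S^1\to\C^2$ for which $t\mapsto(t^d,\gamma(t))$ is injective. Let $\mathcal E$ be the space of neat embeddings $D^2\to D^2\times\C^2$ whose boundary has this form.

Restriction $\mathcal E\to\mathcal Y$ is a fibration. The factor $\C^2$ frames the normal space at $*$, so $\K$ acts on $\mathcal E$ over $\mathcal Y$ by connected sum near $*$. Acting on any point of a fiber gives a homotopy equivalence from $\K$ to that fiber. It follows that transport along a loop $\lambda$ in $\mathcal Y$ is connected sum with $\partial\lambda$, where the connecting map $\partial\colon\Omega\mathcal Y\to\K$ is an $H$-map.

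For large $R$, a small reparametrization makes the first component of $f^R$ equal to $t^d$ near the unit circle. Restricting to the unit disc gives a map $B\to\mathcal E$, whose boundary is close to the constant braid $(t^{d_2},t^{d_3})$. Straightening the boundary and extending by $\mu$ recovers $e^R$ up to homotopy. The same applies to $f'$, with the same reparametrization.

Over $B$, the family $\Phi$ is homotopic to the identity through diffeomorphisms which preserve $X$. To see this, view it as an automorphism $\Phi_X$ of the plane depending on $X$, and deform it through $\Phi_{\tau X}$ to $\Phi_0$. Remove the constant term, contract to the linear part by dilations, and apply Lemma~\ref{L:GL}. So the two maps $B\to\mathcal E$ are homotopic. Since $v$ is primitive, $\nu_w(f')-\nu_w(f)$ is a pullback of $\partial^*v$. It remains to show that $\partial^*v=0$.

Let $Y=C_d(\C^2)$. A closed braid is a path in $Y$ from a configuration to its cyclic shift, so there is a fibration $\Omega Y\to\mathcal Y\to Y$. The space $Y$ is $2$-connected. Its rational homotopy is generated under Whitehead products by the three-spheres which link the diagonals \cite{FH01}, and so lies in odd degrees. In particular $\Omega\mathcal Y$ is connected. As $\partial^*v$ is primitive, it suffices to evaluate it on $\pi_N(\Omega\mathcal Y)\otimes\Q$.

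Write $N=2j-1$. Since $N\geq2n$, we have $j>n$. The group $\pi_N(\Omega\mathcal Y)\otimes\Q$ is a quotient of $\pi_N(\Omega^2Y)\otimes\Q$, which is spanned by Whitehead products of $j$ of the three-spheres. The map $\Omega^2Y\to\K$ takes a fixed knot and replaces its $d$ sheets over a small square near $\partial D^2$ by the graph of a map from the square to $Y$.

Each three-sphere corresponds to a loop in $\Omega^2Y$. This loop bounds a disc of maps from the square to $(\C^2)^d$, which meets the diagonals once and transversally. The Hurewicz map takes Whitehead products to Browder brackets, up to sign \cite{CLM}. An iterated bracket of $j$ of these loops is a map $T^{j-1}\times T^j\to\Omega^2Y$. Here the first torus moves $j$ disjoint little squares, and the second runs through one loop in each of them.

Filling in the $j$ loops gives a family with $j$ double points over $T^{j-1}$. It is null-homotopic through immersions, because graphs form a convex set. As $j>n$, the class $v$ vanishes on it.
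\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

Let $f=(x,y,z)$ be any knot with $x$ non-constant. Define $\nu^1(f)$ by scaling $x$ to be monic, applying an automorphism fixing $X$ which makes the knot normal, and evaluating $\nu_w$. By Propositions~\ref{P:even} and~\ref{P:odd}, the result does not depend on the automorphism, provided that one exists. Define $\nu^2$ and $\nu^3$ in the same way.

If $y$ and $z$ are constant, then $x$ is linear, the automorphism exists, and $\nu^1(f)=0$. Suppose next that $x$ and $y$ are non-constant and $k(x,y)=k(t)$. Then $k[x,y]$ has finite codimension in $k[t]$, so it contains polynomials of all large degrees. Adding one of large prime degree to $z$, and scaling, makes $f$ normal. Thus $\nu^1(f)$ and $\nu^2(f)$ are defined and equal.

In general, put $\tilde y=y+\lambda z$ and $\tilde x=x+\lambda'z$ for generic $\lambda,\lambda'\in k$. The primitive element theorem gives $k(x,\tilde y)=k(t)$, so $\nu^1(f)$ is always defined. If $y$ is also non-constant, then $k(\tilde x,\tilde y)=k(\tilde x,y)=k(t)$ as well. Therefore
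\begin{align*}
\nu^1(x,y,z)&=\nu^1(x,\tilde y,z)=\nu^2(x,\tilde y,z)=\nu^2(\tilde x,\tilde y,z)\\
&=\nu^1(\tilde x,\tilde y,z)=\nu^1(\tilde x,y,z)=\nu^2(\tilde x,y,z)=\nu^2(x,y,z).
\end{align*}
By symmetry, all those $\nu^i(f)$ which are defined agree. Let $\nu_w(f)$ be their common value.

By construction, $\nu_w(f)$ is unchanged by an automorphism fixing a coordinate which is non-constant on $f$. Suppose that $\Phi$ fixes $X$ and that $x$ is constant. By Jung's theorem, $\Phi$ acts on the plane of $f$ as a product of automorphisms fixing $Y$ or $Z$. At each step, either the fixed coordinate is non-constant on the knot, or both knots are lines parallel to an axis. So $\nu_w$ is invariant under $G$.

If $g$ is odd then $N$ is even, and Proposition~\ref{P:even} gives invariance under all automorphisms. This proves (1). Part (2) is immediate for a diagram with no double points. Otherwise it follows from Proposition~\ref{P:type}, since $z-z_h\in k[x,y]$ whenever $z$ has heights $h$.\qed

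\section{Examples}\label{S:ex}

\subsection{Wheels}

For two chords let
$$r_{ij}=\ell\left(\frac{(a_i-a_j)(b_i-b_j)}{(a_i-b_j)(b_i-a_j)}\right)\in H^1(C_{2n}).$$
On the real line, the sign of this cross-ratio records whether the chords cross. For odd $n\geq3$ put
$$w_n=\sum_{\sigma\in\Sigma_n}\sgn(\sigma)\,r_{\sigma(1)\sigma(2)}\,r_{\sigma(2)\sigma(3)}\cdots r_{\sigma(n)\sigma(1)}.$$

The class $r_{ij}$ is bilinear in the divisors $[a_i]-[b_i]$ and $[a_j]-[b_j]$. Each chord occurs twice in each term, so $w_n$ has the required symmetries. The residue $R(a,b,c)$ is an alternating bilinear function of $[a]-[b]$ and $[a]-[c]$, and is therefore cyclically invariant. Moreover $r_{ij}$ vanishes when the two chords lie in different half-planes. So $w_n$ is a primitive weight system with one loop.

In the iterated residue along $b_1=a_2,\ b_2=a_3,\ \dots,\ b_n=a_1$, only the $2n$ dihedral permutations contribute. As $n$ is odd, they all do so with the same sign, and $w_n\neq0$. The first of our invariants is thus $\nu_{w_3}$, with values in $H^6(k)$.

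\subsection{Graphs with many loops}

Let $\mathcal P_{g,s}$ be the space spanned by connected unitrivalent graphs with first Betti number $g$ and with $s\geq1$ legs, modulo the IHX relation. A graph is oriented by an ordering of its edges up to even permutation.

\begin{proposition}\label{P:graphs}
The space of primitive weight systems of order $n$ with $g$ loops has the same dimension as $\mathcal P_{g,s}$, where $s=n-g+1$. It is zero if $n\geq2$ and $g\leq0$.
\end{proposition}

\begin{proof}
Arone and Turchin \cite{AT15} split $H^*(\Kb)$ by a complexity $n$ and a Hodge degree $s$, and compute each summand in two ways. In the complex of Theorem~\ref{T:AT}(2), the summand has terms $\widehat H^{5n}(C_p(\R^6))\otimes H^{p-s}(C_p)$ of degree $5n-p-s$, for $p\leq2n$. Its cohomology in the lowest degree $N=3n-s$ is the kernel of the differential at $p=2n$. By the computation at the start of the proof of Proposition~\ref{P:integrate}, this kernel is the space of weight systems.

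Their second complex is the free graded commutative algebra on connected graphs with legs and with internal vertices of valence at least three. A connected graph has complexity $g+s-1$ and Hodge degree $s$. The lowest degree is attained exactly by the unitrivalent graphs. Hence weight systems have the same bigraded dimensions as the free graded commutative algebra on $\bigoplus\mathcal P_{g,s}$.

Weight systems form a connected graded Hopf algebra. The product is the signed sum over all ways of dividing the chords between two factors. The coproduct is restriction to two half-planes. Both are graded commutative with respect to $N$, so this algebra is free on its primitives. Comparing generators gives the first claim, since $N=3n-s=2n+g-1$.

For the second claim, a unitrivalent tree with at least three legs has two legs at one vertex. Exchanging them reverses the orientation, so the tree is zero.
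\end{proof}

The next bound uses planar surfaces, as in the classical lower bounds of Bar-Natan and Dasbach \cite{BN95,Da00}.

\begin{proposition}\label{P:planar}
If $g\geq3$ and $s\equiv g\pmod2$, then $\dim\mathcal P_{g,s}$ is at least the number of partitions of $s-\binom{g+1}2$ into parts from $\{2,\dots,g+1\}$.
\end{proposition}

\begin{proof}
A non-zero graph consists of a trivalent graph $\Gamma$ with legs attached along its edges. Reversing an edge with $j$ legs reverses a list of $2j+1$ edges, which gives the sign $(-1)^j$. The IHX relations at legs are the coboundary relations at the vertices of $\Gamma$. So $\mathcal P_{g,s}$ is the space of pairs $(\Gamma,P)$ with $P\in\operatorname{Sym}^sH^1(\Gamma)$, modulo IHX at the edges of $\Gamma$.

The space of metric ribbon graphs of genus zero with $g+1$ numbered faces is the oriented manifold $\mathcal M_{0,g+1}\times\R_{>0}^{g+1}$; see \cite{Ko92}. Its top cells are the trivalent graphs, with edge lengths as coordinates. Thus a planar ribbon structure with numbered faces gives a sign $\epsilon$ to each ordering of the edges of $\Gamma$.

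Let $\partial_0,\dots,\partial_g\in H_1(\Gamma)$ be the boundaries of the faces; they add up to zero. Let $Q$ be an alternating polynomial of degree $s$ in $g+1$ variables with sum zero. Consider
$$(\Gamma,P)\mapsto\sum\epsilon\,\big\langle P,Q(\partial_0,\dots,\partial_g)\big\rangle,$$
where the sum is over planar ribbon structures with numbered faces. The terms of an IHX relation cancel in pairs, namely the two top cells adjacent to each cell of codimension one. So this is a linear function on $\mathcal P_{g,s}$.

Take $\Gamma$ planar and $3$-connected. By Whitney's theorem it has just two planar ribbon structures, which are mirror images. Renumbering the faces multiplies both $\epsilon$ and $Q$ by the sign of the permutation. Mirroring is complex conjugation on $\mathcal M_{0,g+1}$, so it multiplies $\epsilon$ by $(-1)^{g-2}$. It multiplies $Q(\partial)$ by $(-1)^s$. The sum is therefore $\pm2(g+1)!\,\langle P,Q(\partial)\rangle$, which determines $Q$.

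Finally, the polynomials $Q$ are the products of the Vandermonde determinant with polynomials in the elementary symmetric functions of degrees $2,\dots,g+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:second}(2)]
Choose $g\equiv N-1\pmod4$ with $\sqrt N/2\leq g\leq\sqrt N/2+4$. Then $s=(N-3g+3)/2$ is congruent to $g$ modulo two, and $s-\binom{g+1}2=3N/8+O(\sqrt N)$. Any subset of $\{4,\dots,g+1\}$ has sum at most $N/8+O(\sqrt N)$. For large $N$ it can therefore be completed by twos and threes to a partition of $s-\binom{g+1}2$. This gives $2^{g-2}$ partitions.
\end{proof}

\section{Generic knots, bridge number, and geometric consequences}\label{S:geo}

\subsection{The invariants are independent}

\begin{proof}[Proof of Theorem~\ref{T:second}(1)]
Fix $d\geq4n+8$. Consider the variety of triples $(x,y,c)$, where $x$ and $y$ are monic of degree $d$ and $c\in C_{2n}$ is a list of transverse double points of $(x,y)$. By interpolation, it is a non-empty open subset of an affine bundle over $C_{2n}$. It is \'etale over the space of pairs $(x,y)$.

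Take its generic point, defined over an algebraically closed $k_0\subset\C$ of finite transcendence degree. Then $(x,y)$ is a generic pair, and hence a diagram, by a dimension count. The $2n$ entries of $c$ are algebraically independent. Choose $z$ so that its heights are algebraically independent over $k_0$.

Take a non-trivial linear combination of the $\nu_w$ of one degree $N$. Let $j$ be the highest order which occurs, and let $w\neq0$ be the corresponding combination of weight systems of order $j$. By Theorem~\ref{T:main}(2) and its proof, the value of our combination is $\sum_I\ell(h_{i_1})\cdots\ell(h_{i_{|I|}})c_I$, where $c_I\in H^*(k_0)$ and
$$c_{\{1,\dots,j\}}=w(a_1,b_1;\dots;a_j,b_j).$$
The class $w$ is represented by a non-zero logarithmic form \cite{Ar69}. Its pullback along a dominant map is again a non-zero logarithmic form, and so has a non-zero cohomology class \cite{De71}. Thus $c_{\{1,\dots,j\}}\neq0$.

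It remains to see that the monomials in the $\ell(h_i)$ are independent over $H^*(k_0)$. By induction it is enough to treat one transcendental $h$. Suppose that $\alpha+\ell(h)\alpha'=0$ with $\alpha,\alpha'\in H^*(k_0)$. Finite covers are injective on rational cohomology, so this relation holds on a dense Zariski open subset of some $S\times\C^*$. Taking the residue along $h=0$ gives $\alpha'=0$ on a dense Zariski open subset of $S$. Then $\alpha=0$ as well.
\end{proof}

\subsection{Loops bound the degree of a coordinate}

\begin{proposition}\label{P:bridge}
Let $f=(x,y,z)$ be a knot. Suppose that $x$ is monic and non-constant, and that its coefficients generate a field of transcendence degree $\delta$. If $w$ has $g>\delta+1$ loops, then $\nu_w(f)=0$.
\end{proposition}

\begin{proof}
The hypothesis says that $N>2n+\delta$. By an automorphism fixing $X$, we may make $f$ normal, with $y$ and $z$ of degrees at least $4n+12$. Let $V$ be the affine space of all monic pairs $(y,z)$ of these degrees. In $V$, values and first derivatives at any $2n+6$ points can be prescribed independently.

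Call a list $c$ of $j\leq n+1$ chords \emph{admissible} if $x(a_i)=x(b_i)$ for all $i$, and these numbers are distinct regular values of $x$. Let $V_c\subset V$ be the affine subspace on which the chords of $c$ are double points of $(x,y,z)$. Let $U_c\subset V_c$ be the open set of immersions which have no other double points, and which have independent tangents at the given ones.

The pairs $a\neq b$ with $x(a)=x(b)$ form a variety of dimension at most one. A further double point at a given pair imposes two conditions on $V_c$. So does dependence of the tangents at a given admissible chord, and so does failure of immersion at a critical point of $x$. For $j\leq n$ it follows that, outside a subset of codimension two, each point of $V_c\setminus U_c$ lies in some $U_{c'}$, where $c'$ is admissible and has one more chord. We may also require that $(x,y)$ be an immersion at these points, since that fails only under one further condition.

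Along $U_c$, the locus of non-embeddings in $V$ consists of $j$ smooth transverse branches. Take the iterated residue, along these branches, of the class which defines $\nu_w$. This assigns to each $q\in U_c$ a class $\nu_c(q)\in H^{N-j}(k)$, natural in $k$. Up to sign, the residue of $\nu_c$ at a point of $U_{c'}$ is $\nu_{c'}$.

We prove by descending induction on $j$, for all $k$ at once, that these classes vanish. For $j=n+1$ we need only points where $(x,y)$ is an immersion. There the residue is the integral of $v$ over a family with $n+1$ double points, by Lemma~\ref{L:null}, and so it is zero.

Let $j\leq n$ and $q\in U_c$. Enlarging $k$, join $q$ by a line to a generic point of $V_c$. With parameter $u$, this line leaves $U_c$ only at finitely many points $u_i$. At each of them it crosses the complement transversally at a point of some $U_{c'}$, with $(x,y)$ an immersion. By the Leray--Hirsch theorem, the class $\nu_c$ on the punctured line has the form
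$$\alpha_0+\sum_i\ell(u-u_i)\,\alpha_i.$$
The residues $\alpha_i$ vanish by induction. Hence $\nu_c(q)$ equals the value at the generic point, and so does not depend on $q$.

Each $b_i$ is algebraic over the field generated by $a_i$ and the coefficients of $x$. So $U_c$ has a point over an algebraically closed field of transcendence degree at most $\delta+j$. The class $\nu_c$ vanishes at that point, because its degree $N-j$ exceeds $\delta+j$. This completes the induction, and the case $j=0$ is the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:second}(3)]
If $x$ is constant, then $f$ lies in a plane. By the Abhyankar--Moh--Suzuki theorem \cite{AM75,Su74}, it is then rectified by an element of $G$, and $\nu_w(f)=0$. Otherwise scale $x$ to be monic. Then $\delta\leq\deg x$, and Proposition~\ref{P:bridge} gives $\deg x\geq g-1$. The same holds for $y$ and $z$, since $G$ contains the permutations of the coordinates.
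\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:bridge}]
Choose an odd $g\geq d+3$. By Propositions~\ref{P:graphs} and~\ref{P:planar} there is a non-zero primitive weight system $w$ with $g$ loops. By Theorem~\ref{T:second}(1) there is a knot $f$ over $\C$ with $\nu_w(f)\neq0$. Since $g$ is odd, $\nu_w(\Phi\circ f)\neq0$ for every automorphism $\Phi$. So every component of $\Phi\circ f$ has degree at least $g-1>d$.
\end{proof}

\end{document}
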